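\documentclass[11pt]{amsart}

\usepackage{amsthm, amsfonts, amssymb}
\usepackage{hyperref}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\vv}{\mathbb{V}}
\newcommand{\leg}{\Lambda}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\sps}{\mathfrak{s}}
\newcommand{\spk}{\mathfrak{k}}
\newcommand{\spinc}{\mathrm{Spin}^c}
\newcommand{\dfn}[1]{\textbf{#1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[A Counterexample to the Fillability Conjecture]{Quasipositive Knots with Sharp HOMFLY Bound and No Lagrangian Filling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
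We disprove the conjecture of Hayden and Sabloff that every quasipositive knot with sharp HOMFLY bound has a Legendrian representative with an exact orientable Lagrangian filling. The proof rests on a theorem that splits a Lagrangian filling along an arbitrary tangle decomposition of its boundary.
\end{abstract}

\maketitle

\section{Introduction}

Call a Legendrian link in the standard contact $3$-sphere \dfn{fillable} if it bounds an exact orientable Lagrangian surface in the $4$-ball, and call a smooth link fillable if one of its Legendrian representatives is. Chantraine showed that such a surface realizes the slice genus \cite{chantraine}, and his result led to the following problem:
\begin{quote}
Characterize the fillable knots in terms of smooth knot theory.
\end{quote}

Two necessary conditions are known. A fillable knot is quasipositive, by work of Eliashberg \cite{el:pushoff} and of Boileau and Orevkov \cite{bo}. Further, a filling induces an augmentation and hence a normal ruling, so the HOMFLY bound on the Thurston--Bennequin number is sharp \cite{rutherford}. Hayden and Sabloff proposed that these conditions solve the problem.

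\begin{conj}[{\cite[Conjecture 1.3]{hs}}] \label{conj:hs}
A knot is fillable if and only if it is quasipositive and its HOMFLY bound is sharp.
\end{conj}

The families studied so far are consistent with the conjecture. Positive knots are fillable \cite{hs}, and they are the only fillable alternating knots \cite{cns}. Lipman and Sabloff determined the fillable Legendrian $4$-plats \cite{ls}, Tagami treated many almost positive links \cite{tagami}, and Hughes and Ma proved the conjecture for closures of $3$-braids \cite{hm}. In slice genus zero, Mark and Tosun showed that a slice Legendrian knot with $tb=-1$ and quasipositive transverse push-off is fillable \cite[Corollary 2.10]{mt}, and Breen and Zupan settled the case of knots with star-shaped ribbon disks \cite{bz}. Our main result is that the conjecture is false.

\begin{thm} \label{thm:main}
For every sufficiently large $g$, there is a quasipositive knot of slice genus $g$ whose HOMFLY bound is sharp and none of whose Legendrian representatives is fillable.
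\end{thm}

Each of these knots has a single Legendrian representative with both an oriented normal ruling and a transverse push-off that bounds a symplectic surface. The theorem excludes all exact orientable fillings, whether or not they are decomposable and whatever their Maslov class. We make no attempt to minimize $g$, and the conjecture remains open for slice knots.

Our obstruction applies in the first instance to links. The next theorem lets us pass from links to knots.

\begin{thm} \label{thm:split}
Let $L$ be a filling of a Legendrian link $\leg$, and let $S$ be a smooth sphere that meets $\leg$ transversely in $2n>0$ points and bounds balls $B_1$ and $B_2$. There is a trivial $n$-string tangle $(H,t)$ with boundary $(S,S\cap\leg)$ such that the two links
\[(\leg\cap B_i)\cup t\ \subset\ B_i\cup H\cong S^3\]
have Legendrian representatives with fillings $L_i$ satisfying
\[\chi(L_1)+\chi(L_2)=\chi(L)+n.\]
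In particular, each connected summand of a fillable link is fillable.
\end{thm}

Several earlier ideas enter the proofs. The link from which we start lies in solid tori modeled on the non-thickenable tori of Etnyre and Honda \cite{eh:cabling} and of Etnyre, LaFountain, and Tosun \cite{elt}; related annuli with Legendrian boundary were studied by Dynnikov and Prasolov \cite{dp}. Playing a contact structure against its conjugate to obstruct fillings is an idea of Ghiggini \cite{ghiggini}, which builds on work of Plamenevskaya \cite{plam}. Theorem~\ref{thm:split} is a relative form of Eliashberg's splitting of symplectic fillings \cite{el:discs}; compare Orevkov's theorem on quasipositive connected sums \cite{orevkov}. Its proof uses neck stretching to keep holomorphic disks away from a Lagrangian, as in the work of Dimitroglou Rizell and Evans \cite{de}.

Section~\ref{sec:links} collects the invariants that we need, and Section~\ref{sec:fillings} reviews constructions of fillings and obstructions to them. Section~\ref{sec:proof} proves Theorem~\ref{thm:main}, using Theorem~\ref{thm:split} in its last step. Section~\ref{sec:split}, which is independent of Section~\ref{sec:proof}, proves Theorem~\ref{thm:split}.

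\section{Legendrian Links and their Invariants}
\label{sec:links}

This section sets notation and records known results. All links are oriented, $tb$ and $r$ denote the total Thurston--Bennequin and rotation numbers of a link, and $S_\pm$ denotes stabilization. We use convex surface theory freely; see \cite{honda}.

\subsection{Push-offs and Rulings}

The positive transverse push-off of $\leg$ has self-linking number $tb(\leg)-r(\leg)$. Two Legendrian links have isotopic positive (resp.\ negative) push-offs if and only if they become isotopic after negative (resp.\ positive) stabilizations \cite{efm}. Bennequin's inequality
\[tb(\leg)+|r(\leg)|\leq-\chi(F)\]
holds for Seifert surfaces $F$ and, by Rudolph \cite{rudolph}, for oriented surfaces in $B^4$ without closed components.

A normal ruling is \dfn{oriented} if all of its switches are positive crossings. Its existence is invariant under Legendrian isotopy.

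\begin{thm}[\cite{rutherford}] \label{thm:ruling}
A Legendrian link has an oriented normal ruling if and only if its Thurston--Bennequin number equals the HOMFLY upper bound on $tb+|r|$. In that case $tb$ is maximal, $r=0$, and every Legendrian link with the same smooth type and the same $tb$ has an oriented normal ruling.
\end{thm}

\begin{thm}[\cite{evhm}] \label{thm:evhm}
If a link in $S^3$ is fibered with fiber $F$, then any two transverse representatives with self-linking number $-\chi(F)$ are transversely isotopic.
\end{thm}

\subsection{Circle-Invariant Contact Structures}

An $S^1$-invariant contact structure on $\Sigma\times S^1$ is determined up to isotopy by its \dfn{dividing set} $\Gamma\subset\Sigma$, over which the fibers are Legendrian, together with the signs of the complementary regions, over which the fibers are positively or negatively transverse \cite{lutz}. We use three standard facts. The push-offs of a fiber over $\Gamma$ are the fibers over the two adjacent regions. Two fibers over the same component of $\Gamma$ are Legendrian push-offs of one another. Finally, if $\Gamma$ is disconnected and one of its components bounds a disk, then the contact structure is overtwisted.

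Let $\Pi$ denote the invariant contact structure on $(\text{annulus})\times S^1$ whose dividing set consists of two boundary-parallel arcs, one at each end, both cutting off negative half-disks.

\subsection{Sutured Floer Homology}
\label{ssec:sfh}

We work over $\ff=\zz/2$ and suppress the orientation reversals from the notation. A contact manifold $(M,\xi)$ with convex boundary has a class $EH(\xi)\in SFH(M)$. It vanishes if $\xi$ is overtwisted, and it is nonzero if $(M,\xi)$ embeds in a Stein fillable contact manifold \cite{hkm:eh}. For a closed manifold with a Darboux ball removed, it is the Ozsv\'ath--Szab\'o class $c(\xi)\in\widehat{HF}$. We need the following properties.

\begin{description}
\item[Gluing] Attaching a contact manifold along part of $\partial M$ induces a linear map on $SFH$ that respects relative $\spinc$ structures and takes contact classes to contact classes \cite{hkm:tqft,jz}. If a closed component would result, we remove a Darboux ball from the attached piece.

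\item[Cobordism] A smooth cobordism $Z$ of sutured manifolds that is a product along the boundary induces maps $F_{Z,\sps}$, indexed by relative $\spinc$ structures, with sum $F_Z$. These obey the composition law, and they commute with gluing maps when $Z$ is extended by a product. They recover the Ozsv\'ath--Szab\'o maps in the closed case, and the map of a Weinstein cobordism, from its convex to its concave end, preserves the contact class \cite{juhasz,jz}.

\item[Bypass relation] Three $S^1$-invariant structures that agree outside a disk in the base, and whose dividing sets in the disk are the three rotations of a family of three parallel arcs, have contact classes that sum to zero \cite[\S7]{hkm:tqft}.

\item[The thickened torus] For $(\text{annulus})\times S^1$ with two fibers as sutures on each end, $SFH$ splits by relative $\spinc$ structure as
\[\vv=\vv_{-1}\oplus\vv_0\oplus\vv_1,\]
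where consecutive structures differ by the class of a fiber. The summand $\vv_1$ is generated by $h=EH(\Pi)$, and $\vv_{-1}$ by the same dividing set with opposite signs. The summand $\vv_0$ is spanned by the classes of the dividing sets made of two arcs running from one end to the other \cite[\S7]{hkm:tqft}.
\end{description}

Capping both ends of the thickened torus with standard neighborhoods of Legendrian fibers gives $S^2\times S^1$. The dividing sets spanning $\vv_0$ give the tight structure, and those generating $\vv_{\pm1}$ give overtwisted ones. Thus the gluing map has the form $v\mapsto\epsilon(v)\,c(\xi_{\mathrm{tight}})$ for a functional $\epsilon:\vv\to\ff$ supported on $\vv_0$.

A \dfn{positive layer} is a region $N(K)\setminus N(S_+^mK)$ between standard neighborhoods, where $K$ is a Legendrian fiber oriented by $S^1$.

\begin{lem} \label{lem:torus}
\leavevmode
\begin{enumerate}
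\item Attaching $\Pi$ to one end takes $v\in\vv$ to an element whose $\vv_1$ component is $\epsilon(v)h$.
\item If $\sigma$ is the map given by attaching positive layers to one or both ends, then $\sigma(h)\neq0$, and $\epsilon$ factors through $\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Only $\vv_0$ can contribute to the $\vv_1$ component in (1), and attaching $\Pi$ to two arcs running across the annulus gives $\Pi$ again.

For (2), cap both ends of $\Pi$. The dividing set on $S^2$ is then two circles, each bounding a negative disk. The complement of one fiber over each of these disks is
\[\bigl(T^2\times(-\pi,\pi),\ \ker(\cos z\,dx-\sin z\,dy)\bigr),\]
which embeds in the Stein fillable $T^3$. The two fibers are negative push-offs of the cores of the caps, so they may be taken to miss the positive layers. Hence $\sigma(h)\neq0$. The last claim holds because a positive layer and a smaller cap together make up the original cap.
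\end{proof}

\section{Lagrangian Fillings of Legendrian Links}
\label{sec:fillings}

Here we fix the definition of a filling, describe moves that preserve the two conditions in Conjecture~\ref{conj:hs}, and record the way in which Floer homology detects exactness.

\subsection{Lagrangian Fillings}

\begin{defn}
Let $(X,\lambda)$ be a star-shaped domain in the standard $\rr^4$. A \dfn{filling} of a Legendrian link $\leg\subset\partial X$ is an oriented, properly embedded Lagrangian surface $L$ with boundary $\leg$ that is tangent to the Liouville field near $\partial X$ and on which $\lambda$ has a primitive that vanishes near $\partial L$.
\end{defn}

This is equivalent to the usual definition in the symplectization of $\rr^3$. We may also allow $X$ to be any Liouville domain bounded by $S^3$: its boundary is the standard contact sphere, and its completion is symplectomorphic to $\rr^4$ by a map that is cylindrical at infinity \cite{gromov,mcduff}. A filling has no closed components \cite{gromov}, and it forces $tb(\leg)=-\chi(L)$ and $r(\leg)=0$ \cite{chantraine}. Thus $tb(\leg)$ and $\chi(L)$ are both maximal. Any union of components of $L$ is a filling of its own boundary.

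\subsection{Constructions of Lagrangian Cobordisms}

The \dfn{elementary moves} are Legendrian isotopy, the addition of a split unknot with $tb=-1$, and oriented band surgery along a Legendrian arc. Each is realized by an exact Lagrangian cobordism from the old link up to the new one \cite{rizell,ehk}. Any coherent smooth band can be realized in this way, up to twisting. Elementary moves suffice to take a connected sum with the maximal right-handed trefoil. They also suffice to add the \dfn{double} $J\cup-J^*$ of a Legendrian link $J$ in the complement, where $J^*$ is the Legendrian push-off: for each component of $J$, create an unknot, stretch it along the component, and join its two cusps.

\begin{thm}[\cite{svw}] \label{thm:svw}
Two Legendrian links with the same rotation number can be carried to a common Legendrian link by elementary moves.
\end{thm}

\begin{defn}
A Legendrian link is \dfn{eligible} if it has an oriented normal ruling and its positive push-off bounds a symplectic surface in the ball.
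\end{defn}

An eligible link is quasipositive \cite{bo}, and its HOMFLY bound is sharp by Theorem~\ref{thm:ruling}.

\begin{lem} \label{lem:eligible}
Elementary moves preserve the existence of an oriented normal ruling, and they preserve eligibility.
\end{lem}

\begin{proof}
A new unknot contributes a new ruling disk. After an isotopy, a band joins two facing cusps of the front, and it merges their ruling disks. For the second statement, perturb the Lagrangian cobordism to a symplectic cobordism between the positive push-offs \cite{el:pushoff,eg} and stack it on the given symplectic surface.
\end{proof}

\subsection{An Obstruction to Exactness}

For a Liouville filling $W$ of a connected $(Y,\xi)$, let $\spk$ be the canonical $\spinc$ structure, and regard $W$ minus a ball as a cobordism from $-Y$ to $-S^3$. The next result is due to Plamenevskaya in the Stein case \cite{plam}; we include the argument for Liouville fillings.

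\begin{prop} \label{prop:monomial}
The class $F_{W,\sps}(c(\xi))\in\widehat{HF}(S^3)$ is nonzero if and only if $\sps=\spk$.
\end{prop}

\begin{proof}
We can attach Weinstein handles to make $Y$ a homology sphere. The map of this cobordism in its canonical $\spinc$ structure preserves the contact class, and its maps in the other structures kill it \cite{ghiggini,plam}. By the composition law, we may therefore assume that $Y$ is a homology sphere.

Following \cite{el:caps} and the proof of \cite[Theorem 4.2]{os:genus}, embed $W$ in a closed symplectic manifold $(\widehat W,\omega)$ by capping the connected binding of an open book of genus at least two and then attaching a Lefschetz fibration with $b^+>1$ and fiber $\Sigma$. That proof expresses $F^+_{W,\sps}(c^+(\xi))$ as the sum of the mixed invariants of $\widehat W$ in the structures $\widehat\sps+m\,PD[\Sigma]$, where $\widehat\sps$ equals $\sps$ on $W$ and is canonical on the cap. Different values of $m$ give different degrees. By \cite[Theorem 1.1]{os:symp}, the invariant of the canonical structure is $1$, and every other structure with nonzero invariant has a different value of $c_1\cdot[\omega]$.

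It follows that $F_{W,\spk}(c(\xi))\neq0$. If $F_{W,\sps}(c(\xi))\neq0$ as well, then $\sps$ and $\spk$ have the same degree shift, so the invariant of $\widehat\sps$ is nonzero. Since $\omega$ is exact on $W$, the structure $\widehat\sps$ has the same value of $c_1\cdot[\omega]$ as the canonical one. Hence $\sps=\spk$.
\end{proof}

\section{Proof of the Main Theorem}
\label{sec:proof}

The proof has four steps. In Section~\ref{ssec:link}, we construct an eligible link $\leg_0$ that bounds two annuli in $S^3$. In Section~\ref{ssec:annuli}, we show that it bounds no corresponding pair of Lagrangian annuli. Its smooth type does have other representatives that are fillable, and in Section~\ref{ssec:rigid} we rule these out by adding components. In Section~\ref{ssec:bands}, we join the components into a knot.

\subsection{Constructing a Four-Component Link}
\label{ssec:link}

Let $\cc^*$ act on $\cc^2$ with weights $(3,1)$. The holomorphic form
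\[\eta=(x^2-y^6)(y\,dx-3x\,dy)\]
has weight $10$ and annihilates the orbits. Off the origin, it vanishes only on the curves $x=\pm y^3$, and there to first order. Realize $S^3$ as the level set $\{\rho=1\}$ of a positive function with $\rho(t\cdot p)=|t|^2\rho(p)$ whose logarithm is strictly plurisubharmonic transverse to the orbits. Then $\alpha_0=\operatorname{Im}\partial\log\rho$ defines the standard contact structure, and its Reeb flow is the circle action. The zeros of $\eta$ form two Reeb orbits $O_1$ and $O_2$. Each is an unknot with self-linking number $-1$, and any two regular orbits have linking number $3$.

Write $\eta|_{S^3}=\beta+i\beta'$. On $S^3$ we have $d\eta=10i\,\alpha_0\wedge\eta$, so for a constant $c$,
\begin{equation} \label{eq:contact}
(\beta+c\alpha_0)\wedge d(\beta+c\alpha_0)=10\,\alpha_0\wedge\beta\wedge\beta'+c^2\,\alpha_0\wedge d\alpha_0 .
\end{equation}
The first term is positive away from $O_1\cup O_2$.

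Near $O_j$, choose a holomorphic coordinate $\zeta$ of weight one and an invariant coordinate $w$ so that
\[\eta=\zeta^{10}w\,dw,\qquad \log\rho=\log|\zeta|^2+a|w|^2+O(|w|^3),\quad a>0.\]
To do so, first multiply $\zeta$ by a unit to absorb the harmonic terms of order at most two, and then choose $w$. A $C^2$-small change of $\rho$ removes the error term near $O_j$. Put $\theta=\arg\zeta$, $\varphi=\arg w$, and $v=e^{5i\theta}w$. On a small solid torus $V_j=\{|w|\leq\delta\}$, both $\alpha_0=d\theta+a|w|^2d\varphi$ and $\beta$ are invariant under the circle action generated by $Y=\partial_\theta-5\partial_\varphi$. This action has quotient coordinate $v$, and
\begin{equation} \label{eq:moment}
\beta(Y)=5e^{-5a|v|^2}\operatorname{Im}(v^2),\qquad \alpha_0(Y)=1-5a|v|^2.
\end{equation}
From now on, a \dfn{fiber} in $V_j$ is an oriented orbit of $Y$. Two fibers in the same $V_j$ have linking number $3-5=-2$.

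Let $\kappa_j(|w|)$ be a cutoff function that equals $1$ near $O_j$ and vanishes near $\partial V_j$. For signs $s,s'$ and small $c>0$, set
\[\xi_{ss'}=\ker\bigl(\beta+c(s\kappa_1+s'\kappa_2)\alpha_0\bigr).\]

\begin{lem} \label{lem:model}
The four plane fields $\xi_{ss'}$ are contact structures that agree outside $V_1\cup V_2$, and they have the following properties.
\begin{enumerate}
\item On $V_j$ they are $Y$-invariant, with dividing set two arcs. The central region contains $O_j$ and has the $j$th sign. Changing that sign changes the way in which the arcs match their four endpoints.
\item The structures $\xi_{++}$ and $\xi_{--}$ are tight. In $\xi_{++}$, each $O_j$ has self-linking number $-1$.
\item There is a diffeomorphism of $S^3$ that preserves each $\xi_{ss'}$ and each $V_j$ and acts on the bases by $v\mapsto-v$.
\end{enumerate}
\end{lem}

\begin{proof}
The contact condition follows from (\ref{eq:contact}) where some $\kappa_j=1$, and from the smallness of $c$ elsewhere. Part (1) follows from (\ref{eq:moment}). For (2), deform $\kappa_1+\kappa_2$ linearly to $1$, and then scale $\beta$ to zero. By (\ref{eq:contact}), this is a path of contact forms ending at $\pm c\alpha_0$, along which $O_j$ stays transverse. For (3), use the element $e^{2\pi i/10}\in\cc^*$.
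\end{proof}

In $(S^3,\xi_{++})$, let $K_1,K_2$ be fibers over the two \emph{different} dividing arcs of $V_1$, and let $K_3,K_4$ be fibers over the two arcs of $V_2$. Each $K_i$ is an unknot with $tb=-2$. Its positive push-off is $O_1$ or $O_2$, so $r(K_i)=-1$. Write
\[K=K_1\cup K_2\cup K_3\cup K_4,\qquad \leg_0=K_1\cup-K_2\cup K_3\cup-K_4.\]

\begin{lem} \label{lem:L0}
The link $\leg_0$ is eligible.
\end{lem}

\begin{proof}
The double of $K_2\cup K_4$ is eligible by Lemma~\ref{lem:eligible}. It has the same smooth type as $\leg_0$, and both links have $tb=0$, so $\leg_0$ has an oriented normal ruling by Theorem~\ref{thm:ruling}. The two links also have the same positive push-off, since $K_1$ and $K_2$ push off into the same central region, as do $K_3$ and $K_4$.
\end{proof}

\subsection{Eliminating Lagrangian Annuli}
\label{ssec:annuli}

The goal of this step is the following obstruction.

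\begin{prop} \label{prop:annuli}
Let $K'=K_1'\cup\dots\cup K_4'$ be a Legendrian link whose negative push-off is transversely isotopic to that of $K$. There is no filling that consists of two annuli with boundaries $K_1'\cup-K_2'$ and $K_3'\cup-K_4'$.
\end{prop}

We begin with notation. Let $A_1,A_2\subset B^4$ be any disjoint \emph{smooth} annuli bounded by $K_1\cup-K_2$ and $K_3\cup-K_4$. Their exterior $Z$ is a cobordism from the exterior $E$ of $K$ to $T_1\sqcup T_2$, where $T_j$ is the normal circle bundle of $A_j$. The sutures on $\partial E$ have slope $-2$. Since $K_1$ and $K_2$ have linking number $-2$, the sutures at the two ends of $T_1$ are parallel, and likewise for $T_2$. Thus we have a map
\[F=F_Z:SFH(E)\to\vv\otimes\vv.\]
Let $\nu(x)\in\ff$ be the coefficient of $h\otimes h$ in $F(x)$.

The class $a_j\in H_1(T_j)$ of a suture links both annuli zero times, so it bounds a class $G_j\in H_2(Z,T_1\sqcup T_2)$. By excision, $G_1$ and $G_2$ form a basis of this group. Consequently:
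\begin{itemize}
\item[$(*)$] The relative $\spinc$ structures on $Z$ that extend a given one on $E$ are determined by their restrictions to $T_1\sqcup T_2$, and these restrictions form a coset of $\zz a_1\oplus\zz a_2$.
\end{itemize}

\begin{lem} \label{lem:one}
Let $x$ be the contact class of the exterior of $K$. For every choice of smooth annuli, $\nu(x)=1$.
\end{lem}

\begin{proof}
Let $x_{ss'}$ be the contact class of the exterior, in $(S^3,\xi_{ss'})$, of a link that has two fibers over a \emph{single} dividing arc in each $V_j$. We first expand $x$ in terms of these classes.

Draw the base of $V_1$ with one dividing arc on the left, through the hole left by $K_1$, and one on the right, through the hole left by $K_2$. Choose a disk, missing the holes, that the dividing set meets in three parallel arcs: one from the left arc, and one from each half of the right arc. Apply the bypass relation in this disk. In one of the two new dividing sets, the left arc passes through both holes and the right arc through neither. In the other, the four outer endpoints have the opposite matching, and the hole of $K_2$ meets a single boundary-parallel arc, which cuts off a negative half-disk. The latter is what one obtains by placing both holes on one arc of the opposite matching and attaching $\Pi$ at the hole of $K_2$. Doing the same in $V_2$ gives
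\begin{equation} \label{eq:expand}
x=x_{++}+\Pi_1x_{-+}+\Pi_2x_{+-}+\Pi_1\Pi_2x_{--},
\end{equation}
where $\Pi_1$ and $\Pi_2$ attach $\Pi$ at $K_2$ and $K_4$. These maps commute with $F$. We evaluate $\nu$ on each term.

\emph{The last term.} By Lemma~\ref{lem:torus}(1), its value is $(\epsilon\otimes\epsilon)F(x_{--})$. Capping all four boundary tori takes $x_{--}$ to the contact class of the twice-punctured tight $S^3$. If we compose the capped cobordism with the two tubular neighborhoods of the annuli, each minus a ball, we obtain $B^4$ minus two balls. This is the cobordism of a single Weinstein $1$-handle, so it preserves the contact class. The capped cobordism therefore does not kill that class. The same argument applies to $x_{++}$, so
\begin{equation} \label{eq:cap}
(\epsilon\otimes\epsilon)F(x_{--})=(\epsilon\otimes\epsilon)F(x_{++})=1.
\end{equation}

\emph{The mixed terms.} We show that $(\epsilon\otimes\mathrm{id})F(x_{-+})=0$; the other term is symmetric. It suffices to see that the contact structure defining $x_{-+}$ becomes overtwisted when the two holes in $V_1$ are capped. After capping, the complement of $V_2$ is the same as its complement in $(S^3,\xi_{--})$. This is a tight solid torus with four dividing curves, so a convex meridian disk provides a bypass that reduces their number. The layer of this bypass is $S^1$-invariant, and its dividing set has a boundary-parallel arc joining two adjacent endpoints on the base of $\partial V_2$ \cite{honda}.

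Since $\xi_{--}$ is tight, these endpoints are not matched in $(V_2,\xi_{--})$. Hence they are matched in $(V_2,\xi_{-+})$. By Lemma~\ref{lem:model}(3), there is also such a bypass for the other matched pair. One of the two dividing arcs of $(V_2,\xi_{-+})$ carries no holes, and the corresponding bypass closes it up into a circle that bounds a disk. The structure is therefore overtwisted.

\emph{The first term.} We claim that $\nu(x_{++})=0$. The link defining $x_{++}$ is $K_1\cup K_1^*\cup K_3\cup K_3^*$. Now $K_1\cup K_3$ is a $(2,6)$ torus link, and Legendrian links of this type are determined by the classical invariants of their components \cite{dg}. Hence $K_1=S_-\widetilde K$ for an unknot $\widetilde K$ with $tb=-1$ in the complement of $K_3$. Let $R$ be a ruling curve of slope $-2$ on $\partial N(\widetilde K)$. In the basic slice $N(\widetilde K)\setminus N(K_1)$, the curve $R$ is a stabilization of $K_1^*$, and the stabilization is positive because $r(R)=r(\widetilde K)=0$. Thus
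\[K_1\cup S_+K_1^*\cup K_3\cup K_3^*\quad\text{and}\quad S_-\widetilde K\cup R\cup K_3\cup K_3^*\]
are Legendrian isotopic. If $y$ is the contact class of the exterior of $\widetilde K\cup R\cup K_3\cup K_3^*$, we obtain
\begin{equation} \label{eq:destab}
(\sigma\otimes\mathrm{id})F(x_{++})=(\sigma'\otimes\mathrm{id})F(y),
\end{equation}
where $\sigma$ attaches a positive layer to one end of $T_1$ and $\sigma'$ attaches $N(\widetilde K)\setminus N(K_1)$ to the other.

For $y$, the sutures at the ends of $T_1$ come from the framings $-1$ and $-3$. They are parallel in $T_1$, in a class $b$ that differs from $a_1$ by a meridian. The three $\spinc$ structures that support $SFH(T_1)$ for these sutures differ by multiples of $b$, so at most one lies in a given coset of $\zz a_1$. By $(*)$, the right side of (\ref{eq:destab}) is supported in a single $\spinc$ structure on the first factor. By (\ref{eq:cap}) and Lemma~\ref{lem:torus}(2), this must be the structure coming from $\vv_0$. Since $\sigma(h)\neq0$, the component of $F(x_{++})$ in $\vv_1\otimes\vv$ vanishes, which proves the claim.

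Only the last term of (\ref{eq:expand}) contributes, so $\nu(x)=1$.
\end{proof}

\begin{lem} \label{lem:zero}
Let $K'$ be a Legendrian link of the smooth type of $K$ whose components have $tb=-2$, and let $x'$ be the contact class of its exterior. If $A_1\cup A_2$ is a filling, then $\nu(x')=0$.
\end{lem}

\begin{proof}
Attach two Weinstein round $1$-handles $D^*(S^1\times[0,1])$ to the ball \cite{avdek}, with cores bounded by $K_2'\cup K_3'$ and by $K_1'\cup K_4'$. The cores and the annuli form an exact Lagrangian torus $\Sigma$, in which $a_1=-a_2$. The exterior $Z_0$ of $\Sigma$ is a Liouville cobordism from $(T^3,\xi_\ell)=S^*\Sigma$ to a contact manifold $(M,\xi)$. Smoothly, $Z_0$ is $Z$ extended by a product, and $M$ and $T^3$ are obtained from $E$ and $T_1\sqcup T_2$ by attaching the same two thickened tori.

Regard $T^3$ as a circle bundle over a torus with fiber $a_1$. The structure $\xi_\ell$ is invariant, and its dividing set consists of two parallel curves $\ell$, each crossing the meridian $\mu$ of $\Sigma$ once. Now replace the structures on $T_1$ and $T_2$ by $\Pi$. Since $a_2=-a_1$, the half-disks of the two copies have opposite signs with respect to $a_1$. Their arcs therefore join to form two curves parallel to $\mu$. Call the resulting structure $\xi_\mu$. The gluing map takes $h\otimes h$ to $c(\xi_\mu)$.

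Use $(*)$ to label the $\spinc$ structures on $Z$ as $\sps_{ij}$, so that $F_{Z,\sps_{ij}}(x')$ lies in bidegree $(i,j)$. The canonical one is $\sps_{00}$. We claim that the extension of $\sps_{11}$ to $Z_0$ differs from that of every other $\sps_{ij}$. The restriction to $T^3$ is torsion only if $i=j$. The class $G_1+G_2$ closes up to a class $G\in H_2(Z_0)$. Up to multiples of $[\Sigma]$, which pairs trivially with $G$ and with itself, its image in the handlebody is represented by a Seifert surface for $K_2'\cup K_3'$ together with the core of a round handle. Hence
\[G\cdot G=tb(K_2'\cup K_3')=-2-2+2\cdot3=2.\]
Thus $c_1(\sps_{ii})-c_1(\sps_{00})$ evaluates to $\pm4i$ on $G$, and the claim follows. If $\nu(x')=1$, we conclude that
\begin{equation} \label{eq:extra}
F_{Z_0,\sps_{11}}(c(\xi))=c(\xi_\mu).
\end{equation}

Let $W_0$ be the product of the fiber circle with a solid torus that fills the base with meridian $\mu+\ell$. Both $\ell$ and $\mu$ are longitudes of this solid torus. So $W_0$ has two Liouville structures, each isomorphic to $D^*T^2$, that fill $\xi_\ell$ and $\xi_\mu$ respectively. The first makes $W=W_0\cup Z_0$ a Liouville filling of $(M,\xi)$. The second shows, by Proposition~\ref{prop:monomial}, that some $F_{W_0,\sps}$ is nonzero on $c(\xi_\mu)$. By (\ref{eq:extra}) and the composition law, $F_{W,\sps'}(c(\xi))\neq0$ for some $\sps'$ that restricts to $\sps_{11}$ on $Z_0$. This structure is not canonical, which contradicts Proposition~\ref{prop:monomial}.
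\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:annuli}]
Suppose that the annuli exist. The hypothesis gives $tb(K_i')+r(K_i')=-3$. The first annulus gives $r(K_1')=r(K_2')$ and $tb(K_1')+tb(K_2')=-4$, and similarly for the second. Hence each $K_i'$ has $tb=-2$.

The links $K'$ and $K$ become Legendrian isotopic after the same number of positive stabilizations on each component. Use this isotopy to identify their exteriors and to transport the annuli, as smooth surfaces, to $K$. Then $x'$ and $x$ agree after positive layers are attached, so
\[(\sigma\otimes\sigma)F(x')=(\sigma\otimes\sigma)F(x).\]
The map $\sigma$ keeps distinct $\spinc$ structures distinct and does not kill $h$. Thus $\nu(x')=\nu(x)$, contradicting Lemmas~\ref{lem:one} and~\ref{lem:zero}.
\end{proof}

\subsection{Eliminating Other Legendrian Representatives}
\label{ssec:rigid}

We next add components to $\leg_0$ so that the smooth type of the resulting link remembers the negative push-off of $K$.

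\begin{lem} \label{lem:fibered}
For every Legendrian link $N$, there is a disjoint Legendrian link $B$ with no slice components such that $N\cup B$ is fibered and satisfies $tb-r=-\chi(F)$, where $F$ is the fiber.
\end{lem}

\begin{proof}
Let $(z_1,z_2)$ be the coordinates on the round $S^3$. A grid diagram presents $N$ as a union of Legendrian arcs, with constant $\arg z_1$ and $\arg z_2$, that run between the circles $z_1=0$ and $z_2=0$ \cite{dp}. Each corner may be smoothed on either side of its circle without changing the Legendrian type. Choose the side on which $\arg z_1$ increases, and perturb. Then $N$, and hence a small positive push-off $N^+$, is a closed braid about $z_1=0$.

Choose a vector field $Y$ that is positively transverse to the contact planes and to the pages of $\arg z_1$, is tangent to $N^+$, and equals the Hopf field near the axis. Choose $f_0:S^3\to\cc$ vanishing transversely, with the correct orientation, exactly on $N^+$. Let
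\[f=f_0\cdot(z_1^m-\delta^mz_2^m)\]
with $\delta$ small. The function $d\arg f_0(Y)$ is bounded, while the contribution of the second factor to $d\arg f(Y)$ is at least a positive constant times $m$. For large $m$, then, $\arg f$ is an open book whose binding is $N^+$ together with $m$ Hopf fibers near the axis. Projection along $Y$ identifies the contact planes with the tangent planes of a page, so the binding has self-linking number $-\chi(F)$.

Summing each of the new components with a transverse right-handed trefoil of maximal self-linking number preserves both conclusions. Let $B$ be a Legendrian approximation of the resulting components.
\end{proof}

\begin{prop} \label{prop:link}
There is an eligible Legendrian link $\leg_1$ whose smooth type is not fillable.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:fibered} to $-K$ to obtain a fibered link $N=-K\cup B$. Bennequin's inequality shows that $r(N)=-m$ for some $m\geq0$. We add two further links, whose purpose is to control this rotation number.

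Let $U$ consist of $m$ parallel Legendrian copies of a right-handed trefoil with $tb=0$ and $r=1$, so that $r(N\cup U)=0$. Let $C$ at first be the reversed push-off of $N\cup U$. Then $N\cup U\cup C$ is a double, and so has an oriented normal ruling. By Theorem~\ref{thm:svw}, elementary moves carry $C$ to a link that can also be reached from the maximal unknot. Further moves add trefoil summands until no component is slice. All of these moves can be made in the complement of $N\cup U$, since isotopies extend to ambient contact isotopies and surgery arcs generically miss a link. By Lemma~\ref{lem:eligible}, we arrive at a link $C$ with no slice components such that both $C$ and $N\cup U\cup C$ have oriented normal rulings.

Set $J=B\cup U\cup C$ and
\[\leg_1=\leg_0\cup J\cup-J^*.\]
This link is eligible by Lemmas~\ref{lem:eligible} and~\ref{lem:L0}, and $tb(\leg_1)=0$.

Suppose that $\leg'$ is a representative of its smooth type with a filling $L$. Then $tb(\leg')$ is maximal, so it is zero. The components of $\leg'$ come in antiparallel pairs. Each pair, taken alone, bounds an annulus, and distinct pairs have total linking number zero. Bennequin's inequality therefore shows that every pair has $tb=0$ and $r=0$. In the pair that corresponds to a component of $J$, at least one knot has $tb$ at least that of the component. Orient it like the component, and stabilize it until equality holds. Reorienting the first four components as well, we obtain a Legendrian link
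\[-K'\cup B'\cup U'\cup C'\]
of the same smooth type as $N\cup U\cup C$. Here $K'$ consists of unstabilized components of $\leg'$, and $tb(K')=tb(K)$. Put $N'=-K'\cup B'$.

By Theorem~\ref{thm:ruling}, both $C'$ and $N'\cup U'\cup C'$ have rotation number zero, so $r(N')=-r(U')$. Each component of $U'$ has $tb=0$, and hence odd rotation number. Any two of them, oriented oppositely, bound an annulus and have total $tb=0$, so their rotation numbers are equal. It follows that $|r(N')|\geq m$. Since $tb(N')=tb(N)$, Bennequin's inequality forces equality. Complex conjugation on $\cc^2$ preserves smooth link types and fillability and negates rotation numbers, so we may assume that $r(N')=-m$.

Theorem~\ref{thm:evhm} now says that $N'$ and $N$ have isotopic positive push-offs. The isotopy matches the four unknotted components, and linking numbers show that it respects their division into pairs. After relabeling, $K'$ and $K$ have isotopic negative push-offs. As each pair has $tb=r=0$, we also get $tb(K_i')=-2$.

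It remains to identify the topology of $L$. No component of $L$ is a disk, since the $K_i'$ have $tb\neq-1$ and the other knots in $\leg'$ are not slice. As $\chi(L)=0$, every component is an annulus. The ends of an annulus are concordant up to orientation, so the four unknots are paired with one another. A knot from the first pair and a knot from the second form a link with $tb=-4\pm6\neq0$, so they cannot bound a Lagrangian annulus. Hence $L$ contains the two annuli forbidden by Proposition~\ref{prop:annuli}.
\end{proof}

\subsection{Joining the Components}
\label{ssec:bands}

A band surgery can turn a non-fillable link into a fillable one. Theorem~\ref{thm:split} shows that this cannot happen if the band is sufficiently knotted.

\begin{lem} \label{lem:band}
For every smooth link $\LL$, there is a number $m$ with the following property. Suppose that $\LL'$ is obtained from $\LL$ by surgery along a coherent band, with any twisting, into which $m$ trefoils have been tied in succession. If $\LL'$ is fillable, then so is $\LL$.
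\end{lem}

\begin{proof}
Let $b(\LL)$ be the first Betti number of the double branched cover. It is additive under connected sum and changes by at most one under band surgery. An oriented surface $F\subset B^4$ without closed components satisfies $\chi(F)\leq1+b(\partial F)$ \cite{kt}. Fix such a surface $F$ for $\LL$, and put $\chi_0=\chi(F)-1$. Any filling of $\LL'$ has Euler characteristic at least $\chi_0$. Take $m=b(\LL)+4-\chi_0$.

The band passes through disjoint balls $D_1,\dots,D_m$, each of which meets $\LL'$ in two parallel copies of a knotted arc. Let $t_\infty$ be the trivial tangle in such a ball that cuts the band. Apply Theorem~\ref{thm:split} to $\partial D_1$, keep the outer link, apply the theorem to $\partial D_2$, and so on. After $j$ steps we have a fillable link $\LL_j$, obtained from $\LL'$ by placing trivial tangles $t_1,\dots,t_j$ in the first $j$ balls.

At each step, the inner link is either a knot or a link of two trefoils. Its filling therefore has Euler characteristic at most $1$, and so the Euler characteristic of the outer filling rises by at least $1$. Thus $\LL_j$ has a filling with $\chi\geq\chi_0+j$.

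Suppose that none of $t_1,\dots,t_j$ is $t_\infty$, where $j<m$. If we cut the band in $D_{j+1}$ and retract the two stubs, then $\LL_j$ becomes a connected sum
\begin{equation} \label{eq:sum}
\LL\,\#\,R_1\,\#\cdots\#\,R_j,
\end{equation}
where $R_i$ is the union of $t_i$ and $t_\infty$. Since $t_i\neq t_\infty$, the double branched cover of $R_i$ is a lens space or $S^3$, and $b(R_i)=0$. Hence
\[\chi_0+j\leq1+b(\LL_j)\leq b(\LL)+2.\]
This fails for $j=m-1$, so there is a first index $j+1$ with $t_{j+1}=t_\infty$. The fillable link $\LL_{j+1}$ is then the connected sum (\ref{eq:sum}), and $\LL$ is fillable by the last statement of Theorem~\ref{thm:split}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Begin with the link $\leg_1$ of Proposition~\ref{prop:link}. Join two of its components by an elementary band that is knotted as in Lemma~\ref{lem:band}. The result is eligible, has one fewer component, and has a non-fillable smooth type. Repeating this, we reach an eligible knot whose smooth type is not fillable.

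A connected sum with the maximal right-handed trefoil preserves eligibility, and it preserves non-fillability by Theorem~\ref{thm:split}. An eligible knot has slice genus $(tb+1)/2$, so each such sum raises the slice genus by one.
\end{proof}

\section{Proof of Theorem~\ref{thm:split}}
\label{sec:split}

We will find a ball $H\subset X$, bounded by $S$ and foliated by symplectic disks, such that $L\cap H$ consists of $n$ arcs, each lying in a leaf. We then cut $X$ along $H$. After adding an exact form supported in the interior of $X$, we may assume that $\lambda|_L=0$. Write $\omega=d\lambda$.

\subsection{Positioning the Sphere}

Give $L$ a hyperbolic metric in which each boundary circle has constant geodesic curvature $k>0$. Such a metric exists on every compact surface with boundary: use a round disk, or truncate the funnels of a complete surface. Each homotopy class of paths between two boundary points contains a unique geodesic, and a nonconstant one meets $\partial L$ transversely and only at its ends.

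Let $(x,s)$ be Fermi coordinates near $\partial L$, with $s\leq0$, and let $(p_x,p_s)$ be the dual coordinates. By the Legendrian and Lagrangian neighborhood theorems, $L$ has a neighborhood $D^*_\delta L$, which we call the \dfn{tube}, in which $\partial X=\{s=0\}$ and, near $\partial X$,
\[\lambda=p_x\,dx+p_s\,ds-k^{-1}dp_s.\]
Along $s=0$, the horizontal lift of $\partial_x$ for the Levi-Civita connection is $\partial_x-kp_s\partial_{p_x}+kp_x\partial_{p_s}$. Hence the contact planes $\xi$ on $\partial X$ are spanned by the horizontal and vertical lifts of $\partial_x$.

Let $q_1,\dots,q_{2n}$ be the points of $S\cap\leg$. Isotope $S$, keeping it transverse to $\leg$, so that it agrees with the cotangent fiber near each $q_i$. After a generic perturbation elsewhere, $S$ is convex and the $q_i$ lie on distinct leaves of its characteristic foliation that run from a source to a sink. We may choose the dividing set to pass through all of the $q_i$. It is connected by tightness, so Giroux flexibility, applied away from it, makes the foliation that of a round sphere. Thus $S$ has two elliptic \dfn{poles}, and away from them
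\[\lambda|_S=g\,d\theta,\qquad g>0,\]
for an angular coordinate $\theta$ that takes distinct values at the $q_i$. We adjust the contact form so that the poles have the standard local model in $\cc^2$. We shrink $\delta$ so that the tube meets $S$ only in the $2n$ fibers, and so that these have disjoint ranges of $\theta$.

We use the following form of the theorem on filling by holomorphic disks.

\begin{thm}[\cite{el:discs,ye}] \label{thm:discs}
Let $J$ be an $\omega$-tame almost complex structure on $X$ that preserves $\xi$ and is standard near the poles. Then $S$ bounds a smoothly embedded ball, transverse to $\partial X$, that is foliated away from the poles by embedded $J$-holomorphic disks of Maslov index $2$. The boundary of each disk is a circle on which $\theta$ is strictly increasing of degree one. Near the poles, the disks are those of the local model. Every embedded $J$-holomorphic disk with such a boundary is a leaf.
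\end{thm}

The last statement is the usual uniqueness consequence of positivity of intersections. The areas of the leaves are bounded by $\int_S|\omega|$, independently of $J$.

\subsection{Stretching the Neck}

For a positive function $\varrho$, define $J^\varrho$ on the tube by
\[J^\varrho(v^{\mathrm{vert}})=\varrho(|p|)^{-1}v^{\mathrm{hor}},\qquad v\in TL.\]
Each $J^\varrho$ is compatible with $\omega$ and preserves $\xi$. The choice $\varrho(r)=r$ is cylindrical on the complement of $L$. Let $J_\infty$ be a structure on $X\setminus L$ that makes this choice in the tube and is as in Theorem~\ref{thm:discs} elsewhere. Define $J_\tau$ on $X$ by using $\varrho_\tau(r)=e^{-\tau}\varrho_0(e^\tau r)$ instead, where $\varrho_0$ is constant near $0$ and equals $r$ for $r\geq\delta/2$. Letting $\tau\to\infty$ stretches the neck along $S^*L$.

Convexity confines the leaves to $X$, and their boundary condition in the neck consists of Lagrangian cylinders. So SFT compactness \cite{behwz,abbas} applies: a sequence of $J_\tau$-leaves meeting $L$, with $\tau\to\infty$, has a subsequence that converges to a holomorphic building. We call its components in $X\setminus L$ the \dfn{top components}, and we call the connected pieces of the rest, which lies over $T^*L$, the \dfn{lower pieces}. The two are joined along closed geodesics at interior punctures and along geodesic arcs between the $q_i$ at boundary punctures.

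\begin{lem} \label{lem:building}
In such a limit, the following hold.
\begin{enumerate}
\item There is at least one lower piece, and each lower piece is a disk with no interior punctures and at least two boundary punctures. In particular, the boundaries of the leaves eventually enter the tube.
\item If $J_\infty$ is generic outside the tube, then there is exactly one lower piece. It is a strip whose ends are a geodesic $a$ between two distinct $q_i$ and its reverse. There are exactly two top components, and both are half-planes of index zero.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\lambda|_L=0$, Stokes' theorem shows that the area of a top component is the integral of $g\,d\theta$ along its boundary on $S$. In particular, every top component has boundary.

The punctures between top components and lower pieces correspond to disjoint circles and arcs in the domain disk. An innermost circle would bound either a top component without boundary or a null-homotopy of a closed geodesic in $T^*L$. Both are impossible, so there are no circles. A lower piece with one boundary puncture would give a null-homotopy of a geodesic loop, which is also impossible. A lower piece exists because the leaves meet $L$, and it has a puncture because their boundaries leave the tube. This proves (1).

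For (2), note that $\theta$ is nonconstant on the boundary of each top component. That boundary therefore covers an interval of values of $\theta$ that do not occur in the tube. By monotonicity, a generic such value is taken only once on the boundary of the whole building, and by convexity no interior point maps to $\partial X$. Thus each top component has injective points outside the tube and away from the poles. For generic $J_\infty$, its index is nonnegative.

Here the index is the expected dimension of unparametrized curves, so a leaf has index $1$. A lower piece with $j$ punctures has index $j-1$. Indeed, geodesics have no conjugate points, so we may lift to the universal cover and deform to a flat metric. In $T^*\rr^2=\cc^2$, the real part of such a curve is determined by the $j-3$ conformal parameters of the domain, and the imaginary part has $2$ further parameters. Additivity of the index gives
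\[1=\sum_{\text{top}}\operatorname{ind}+\sum_{\text{lower}}(j-1)+\#\{\text{boundary nodes between top components}\}.\]
Hence there is one lower piece, with $j=2$, and there are two top components, of index zero. The two geodesics are inverse up to homotopy, and so are reverses of each other. Their endpoints are distinct, since otherwise each half-plane would use a full turn of $\theta$.
\end{proof}

\subsection{Straightening the Disks}

For a geodesic arc $a$ with ends on $\partial L$, let $\Sigma_a^c$ be the strip of covectors along $a$ whose normal component equals $c$. Its tangent planes are spanned by the horizontal and vertical lifts of $\dot a$, so it is holomorphic for every $J^\varrho$. The strip $\Sigma_a^0$ meets $L$ in $a$, and the others miss $L$.

\begin{prop} \label{prop:ball}
There is a $J$ for which the ball $H$ of Theorem~\ref{thm:discs} meets $L$ transversely in $n$ arcs that lie in distinct leaves.
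\end{prop}

\begin{proof}
We stretch the neck twice. The first stretching produces the arcs and symplectic disks that contain them. The second moves all other leaves off $L$.

\emph{Step 1: the arcs.} Take $J_\infty$ generic, and apply Lemma~\ref{lem:building} to the leaves through $q_1,\dots,q_{2n}$ along a common sequence $\tau\to\infty$. For each $i$ we obtain a geodesic with an end at $q_i$. Choose $r>0$ small and then $\tau$ large. By the asymptotics of the half-planes, a leaf whose limit has geodesic $a$ is $C^1$-close to $\Sigma_a^0$ in the region $r/2\leq|p|\leq r$, in the cylindrical metric. Its part in $|p|\leq r/2$ is a single strip.

If the geodesics of two leaves had a common end $q_i$ with different directions there, the boundaries of the leaves would cross in the fiber over $q_i$. Thus geodesics with a common end coincide. We obtain $n$ geodesics $a_1,\dots,a_n$ that match the $q_i$ in pairs, and we select one leaf for each.

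These geodesics are simple and disjoint. Otherwise, two lifts $\tilde a,\tilde a'$ to the universal cover of $L$ would cross exactly once, and the strips $\Sigma^0_{\tilde a},\Sigma^0_{\tilde a'}$ would have intersection number one. In the contractible cover of the tube, this number depends only on the boundaries of the strips, up to homotopies that keep them disjoint. The corresponding lifts of the strips in the leaves would then intersect, whereas the leaves are embedded and disjoint.

\emph{Step 2: the disks.} In the selected leaf for $a_j$, interpolate to $\Sigma^0_{a_j}$ in the region $r/2\leq|p|\leq r$, and replace the inner strip by $\Sigma^0_{a_j}$. We obtain disjoint embedded symplectic disks $\Delta_j$ with $\Delta_j\cap L=a_j$. They have Maslov index $2$, their boundaries lie on $S$ and are strictly monotone in $\theta$, and their tangent planes are as close to $J_\infty$-complex as we wish.

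We claim that the normal field $\partial_c$ along the inner strip extends to a nowhere zero normal field on $\Delta_j$ that is tangent to $S$ along the boundary. The obstructions are the relative Maslov indices of the normal bundles of the two remaining half-disks. Since there are no conjugate points, each differs from the index of the corresponding half-plane by the same constant. Both half-planes have index zero, so the two obstructions are equal. Their sum is the normal Maslov index of $\Delta_j$, which is zero. This proves the claim.

We can therefore extend the $\Delta_j$ to families $\Delta_j^c$, $|c|\leq c_0$, of disjoint symplectic disks that have monotone boundaries on $S$, agree with $\Sigma^c_{a_j}$ near $L$, and miss $L$ for $c\neq0$. If $c_0$ is small, a $C^0$-small change of $J_\infty$, supported away from $L$ and the poles, makes all of them holomorphic. The change can preserve $\xi$, which is transverse to the disks, and it preserves tameness. Call the result $J_\infty'$.

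\emph{Step 3: the other leaves.} Stretch $J'_\infty$ in a tube of radius less than $c_0$ on which it is still cylindrical. The $\Delta_j^c$ are holomorphic for every $J'_\tau$, so they are leaves. Their boundaries cover the intersection of $S$ with the new tube. By Lemma~\ref{lem:building}(1), which needs no genericity, all other leaves miss $L$ once $\tau$ is large. Near $a_j$, the ball $H$ coincides with $T^*L|_{a_j}$, which is transverse to $L$.
\end{proof}

\subsection{Cutting the Filling}

The ball $H$ of Proposition~\ref{prop:ball} divides $X$ into pieces $X_i$ with $\partial X_i=B_i\cup H$. The tangle $t=L\cap H$ is trivial, since its arcs lie in disjoint parallel disks, and the surfaces $L_i=L\cap X_i$ satisfy $\chi(L_1)+\chi(L_2)=\chi(L)+n$. It remains to give $X_i$ a Liouville form that vanishes on $L_i$.

Let $P:H\to\rr$ be a submersion whose level sets are the leaves and the poles. Choose its sign so that $dP\wedge\omega>0$ on $H$, oriented as part of $\partial X_i$. Let $u$ be a defining function for $H$ that is negative on the side of $X_i$. Extend $P$ to a neighborhood of $H$ so that it is locally constant on $L$; this is possible because each arc of $t$ lies in a leaf. Write $\alpha=\lambda|_{\partial X}$. Near the poles, where the Reeb field is transverse to $S$, we take $P|_{\partial X}$ to be Reeb invariant and $u|_{\partial X}$ to be, up to sign, the Reeb time from $S$.

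Set
\[\lambda'=\lambda+\psi(u)\,dP,\]
where $\psi(u)=Ce^{-1/(u+\delta')}$ for $-\delta'<u\leq0$ and $\psi=0$ elsewhere on $X_i$. Note that $\psi'\geq\psi/\delta'^2\geq0$. For small $\delta'$,
\[d\lambda'\wedge d\lambda'=\omega\wedge\omega+2\psi'\,du\wedge dP\wedge\omega>0.\]
On $B_i$, we have
\[\lambda'\wedge d\lambda'=\alpha\wedge d\alpha+\psi\,dP\wedge d\alpha+\psi'\,\alpha\wedge du\wedge dP.\]
The form $\alpha\wedge du\wedge dP$ is positive along $S$ away from the poles, because the boundaries of the leaves are positively transverse to $\xi$. Near the poles, it is nonnegative by Reeb invariance, and the middle term vanishes. Elsewhere, the last term dominates the middle one when $\delta'$ is small, whatever the value of $C$. Finally, on $H$,
\[\lambda'\wedge d\lambda'=\lambda\wedge\omega+\psi(0)\,dP\wedge\omega,\]
which is positive when $C$ is large.

Thus the Liouville field of $\lambda'$ points outward along both faces of $X_i$, and rounding the corner gives a Liouville domain bounded by $S^3$. Since $\lambda'$ vanishes on $L_i$, this surface is an exact Lagrangian tangent to the Liouville field. Its boundary is a Legendrian representative of $(\leg\cap B_i)\cup t$, which completes the proof of Theorem~\ref{thm:split}. \qed

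\end{document}
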